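\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\ep{\epsilon}
\def\pt{\partial}
\def\dv{\operatorname{div}}
\def\Rey{\mathrm{Re}}
\def\Pra{\mathrm{Pr}}
\def\Ai{\operatorname{Ai}}
\def\bu{\mathbf u}
\def\fT{\mathcal T}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\cB{\mathcal B}
\def\fD{\mathfrak D}
\def\fN{\mathfrak N}
\def\R{\mathbb R}
\def\ls{\lesssim}

\begin{document}

\title[Critical Mach number for the plane Couette flow]
{The critical Mach number for the plane Couette flow of the full compressible
Navier--Stokes equations at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

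\begin{abstract}
We study the plane Couette flow of the 2-D full compressible Navier--Stokes
equations in a periodic layer with non-slip isothermal walls, at large Reynolds
number and for arbitrary wall temperatures. If the relative speed of the walls is
below the sound speed at the colder wall, the flow is shown to be nonlinearly
exponentially stable for all periods below any given bound. If it is above that
sound speed, then at every large Reynolds number the flow is linearly and
nonlinearly unstable for suitable bounded periods. We also find the sharp condition
for an instability at fixed wave number whose growth rate does not vanish with the
viscosity: one wall must be supersonic relative to the hottest layer of the gas.
In that case every period is unstable. For equal wall temperatures the two critical
Mach numbers are $1$ and $2$.
\end{abstract}

\maketitle

\section{Introduction}
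We consider a viscous, heat-conducting ideal gas that is sheared between two
parallel walls. In the non-dimensional variables of Chen and Ju \cite{CJ}, the
density $\varrho$, velocity $\bu$ and temperature $\fT$ satisfy
\begin{equation}\label{NS}
\begin{cases}
\pt_t\varrho+\dv(\varrho\bu)=0,\\
\varrho(\pt_t\bu+\bu\cdot\nabla\bu)+\ep^{-2}\nabla(\varrho\fT)
 =\mu\Delta\bu+(\mu+\mu')\nabla\dv\bu,\\
\frac{\varrho}{\gamma-1}(\pt_t\fT+\bu\cdot\nabla\fT)+\varrho\fT\dv\bu
 =\kappa\Delta\fT+\ep^2\big(2\mu|\mathbb D\bu|^2+\mu'(\dv\bu)^2\big)
\end{cases}
\end{equation}
for $(x,y)\in\Omega_L=(\R/L\mathbb Z)\times(0,1)$, where $\mathbb D\bu$ is the
symmetric part of $\nabla\bu$. On the walls,
\begin{equation}\label{BC}
\bu=(0,0),\ \fT=\chi\quad\text{at }y=0,\qquad\quad
\bu=(1,0),\ \fT=1\quad\text{at }y=1 .
\end{equation}
The coefficients are expressed through the Mach number $M$, the Reynolds number
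$\Rey$ and the Prandtl number $\Pra$ by
\[
\ep^2=\gamma M^2,\qquad \mu=\frac1{\Rey},\qquad \mu+\mu'=\beta\mu,\qquad
\kappa=\frac{\gamma\mu}{(\gamma-1)\Pra}.
\]
The constants $\gamma>1$ and $M,\Pra,\beta,\chi>0$ are arbitrary and fixed, and we
put $m=(\gamma-1)M^2$. The plane Couette flow is the steady solution
\begin{equation}\label{Couette}
\bu=(y,0),\qquad \fT=T(y):=\chi+(1-\chi)y+\frac{m\Pra}2\,y(1-y),\qquad
\varrho=\rho(y):=\frac1{T(y)} .
\end{equation}

For an incompressible fluid, Romanov \cite{Ro} showed that the Couette flow is
stable at all Reynolds numbers. Quantitative results with non-slip walls at high
Reynolds number were obtained by Chen, Li, Wei and Zhang \cite{CLWZ}, and for more
general profiles by Almog and Helffer \cite{AH}.

Much less has been proved for a gas. Kagei \cite{Ka} established the stability of the
isentropic Couette flow for small Reynolds and Mach numbers. Chen and Ju \cite{CJ}
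did so for \eqref{NS}--\eqref{Couette}, with $L=2\pi$, small $\Rey$ and $M$, and
$|1-\chi|=O(M)$. The stability theorems at high Reynolds number that we know of
concern domains without walls; see \cite{ADM,LWXZ} and the references there.
Instability has been proved for other flows: for Poiseuille-type flows by Kagei and
Nishida \cite{KN} and by Yang and Zhang \cite{YZ}, and for boundary layers by
Masmoudi, Wang, Wu and Zhang \cite{MWWZ1,MWWZ2}, among others.

On the other hand, computations and formal asymptotics have long indicated that the
supersonic Couette flow carries unstable acoustic modes. They go back to Glatzel
\cite{Gl1,Gl2} for constant density, and to Duck, Erlebacher and Hussaini \cite{DEH}
and Hu and Zhong \cite{HZ} for the full system; see also \cite{MDA,DTK,KSS}. Both
inviscid and viscous instabilities are described in these works. We are not aware of
a proof that the viscous flow is unstable for any choice of the parameters, or that
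it is stable at high Reynolds number for any fixed positive Mach number.

The purpose of this paper is to locate the transition between the two behaviors. Let
$y_*$ be the point where $T$ attains its maximum on $[0,1]$, and define
\begin{equation}\label{Machs}
M_w=\frac{M}{\sqrt{\min\{T(0),T(1)\}}},\qquad
M_*=M\max\Big\{\frac{y_*}{\sqrt{T(0)}},\frac{1-y_*}{\sqrt{T(1)}}\Big\}\le M_w .
\end{equation}
The sound speed is $\sqrt T/M$. Thus $M_w$ is the relative speed of the walls divided
by the sound speed at the colder wall, and $M_*$ is the larger of the Mach numbers
of the two walls relative to the hottest layer of the gas.

We use the following notation. The perturbation is
$w=(\varphi,\psi,\theta)=(\varrho-\rho,\bu-(y,0),\fT-T)$, and
\[
\mathcal X=\Big\{w\in L^2(\Omega_L):\int\varphi=0\Big\},\qquad
\mathcal Z=\{w\in\mathcal X\cap H^2(\Omega_L):(\psi,\theta)|_{\pt\Omega_L}=0\}.
\]
A strong solution satisfies $w\in C_t\mathcal Z$ and
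$(\psi,\theta)\in L^2_tH^3\cap H^1_tH^1$ on bounded time intervals. A \emph{mode} with
wave number $k\ge0$ is a nonzero solution $e^{\lambda t+ikx}\hat w(y)$ of the linearized
problem, of zero mass if $k=0$. Real and imaginary parts are written $\Re$ and $\Im$.
The Couette flow is called
\begin{itemize}
\item \emph{stable on $\Omega_L$} if there are $r,b,C>0$ such that every
$w_0\in\mathcal Z$ with $\|w_0\|_{H^2}\le r$ generates a unique global strong solution,
and $\|w(t)\|_{H^2}\le Ce^{-bt}\|w_0\|_{H^2}$;
\item \emph{unstable on $\Omega_L$} if there is an $L$-periodic mode with
$\Re\lambda>0$, and there are $r>0$ and data in $\mathcal Z$, arbitrarily small in
$H^2$, whose strong solutions reach $\|w(t)\|_{L^2}\ge r$.
\end{itemize}

Our first two theorems show that the critical value is $M_w=1$.

\begin{theorem}\label{main1}
Suppose that $M_w<1$. For every $L_0>0$ there exists $\Rey_0$ such that, if
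$\Rey\ge\Rey_0$ and $0<L\le L_0$, then all $L$-periodic modes have $\Re\lambda<0$ and
the Couette flow is stable on $\Omega_L$.
\end{theorem}

\begin{theorem}\label{main2}
Suppose that $M_w>1$. There is an unbounded set $\mathcal K\subset(0,\infty)$ with the
following property. For each $k_*\in\mathcal K$ there exist $h_*,b_*,\Rey_*>0$ such
that, if
\begin{equation}\label{window}
\Rey\ge\Rey_*,\qquad h_*\Rey^{-1/3}\le k-k_*\le2h_*\Rey^{-1/3},
\end{equation}
then there is a mode with wave number $k$ and $\Re\lambda\ge b_*\Rey^{-1/3}$, and the
Couette flow is unstable on $\Omega_L$ for $L=2\pi j/k$, $j=1,2,\dots$. Moreover, for
every $L$ in a dense $G_\delta$ subset of $(0,\infty)$, the flow is unstable on
$\Omega_L$ along a sequence $\Rey\to\infty$.
\end{theorem}

The instability in Theorem \ref{main2} is produced by viscosity. A stronger one sets
in at $M_*=1$.

\begin{theorem}\label{main3}
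{\rm(1)} Suppose that $M_*>1$. For every $L>0$ there exist $b,\Rey_0>0$ such that, for
all $\Rey\ge\Rey_0$, there is an $L$-periodic mode with $\Re\lambda\ge b$ and the
Couette flow is unstable on $\Omega_L$.

\noindent{\rm(2)} Suppose that $M_*\le1$. Then $\limsup\Re\lambda\le0$ along every
sequence of modes with $\Rey\to\infty$ and $k$ in a compact subset of $(0,\infty)$.
\end{theorem}

\begin{remark}
If $\chi=1$, then $M_w=M$ and $M_*=M/2$, for all $\gamma$ and $\Pra$. If
$|1-\chi|\ge m\Pra/2$, then $T$ is monotone and $M_*=M_w$. In the latter case, for each
fixed period and all large $\Rey$, the flow is stable when $M_w<1$ and unstable when
$M_w>1$.
\end{remark}

\begin{remark}
The value $M_w=1$ is not treated. When $M_*\le1<M_w$, we do not claim that every
period is unstable. In Theorem \ref{main1}, $\Rey_0$ is obtained by compactness, and we
do not track how the constants $r,b,C$ depend on $\Rey$.
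\end{remark}

Let us comment on the proofs. The main difficulty in Theorem \ref{main1} is to
exclude all wave numbers and all phase speeds at once, when neither the
compressibility nor the density gradient is small. Sound waves are neutral without
viscosity, so the sign of the viscous correction matters. We obtain it from an exact
identity for the particle displacement. The slow $x$-independent modes feel the
viscous heating at leading order. Here the sharp Poincar\'e inequality for the weight
$y(1-y)$ gives exactly the constant that is needed. For the other modes we move $y$
to a complex contour, which avoids the critical layer except near the walls. This idea is
classical \cite{Lin}, and was developed for the Orr--Sommerfeld equation by
J\'ez\'equel and Wang \cite{JW}. On the contour we split the vorticity into two Airy
layers and a remainder vanishing at the walls, as is done on the real interval in
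\cite{CLWZ}. The resulting estimate is uniform in the wave number and holds at every
Mach number.

The same estimate gives Theorem \ref{main2}. When $M_w>1$, a sound wave trapped at one
wall can travel with the speed of the other wall, and the viscous layer on that wall
amplifies it. This is the mechanism of Tollmien--Schlichting waves. For Theorem
\ref{main3}, the trapped wave is amplified at its critical layer, as in \cite{LL,Mi}.
We detect the unstable eigenvalues by a winding number argument in the spirit of
Penrose \cite{Pe}.

Section 2 collects known facts and the perturbation equations. Section 3 contains the
estimates that are uniform in the Reynolds number. The theorems are proved in Section 4.

\section{Preliminaries}
We write $f\ls g$ for $f\le Cg$, and $f\approx g$ if also $g\ls f$.

\subsection{Some known facts}
Let $A(Z)=\int_Z^{+\infty}\Ai(e^{i\pi/6}t)\,dt$, so that $A'''=iZA'$.

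\begin{lemma}\label{airy}
In the half-plane $\Im Z\le0$ the functions $A$ and $A'$ have no zeros, and
\begin{gather}
\frac{A''(Z)}{A'(Z)}=-(iZ)^{1/2}(1+o(1))\quad\text{as }Z\to\infty,\label{airy1}\\
\Big|\int_0^\infty e^{-at}A'(Z+t)\,dt\Big|\gtrsim
\frac{|A'(Z)|}{(1+a)(1+|Z|)^{1/2}}\quad\text{for }a\ge0.\label{airy2}
\end{gather}
Moreover, as $\zeta\to\infty$ with $\Im\zeta\ge0$,
\begin{equation}\label{H}
H(\zeta):=\frac{iA''(-\zeta)}{A(-\zeta)}=\zeta-e^{i\pi/4}\zeta^{-1/2}+O(|\zeta|^{-2}).
\end{equation}
\end{lemma}
\begin{proof}
By \cite{Ro} and \cite[Lemmas 8.1 and 8.2]{CLWZ}, $A$ has no zeros in $\Im Z\le0$, and
there $|A'/A|\ls(1+|Z|)^{1/2}$ and $\Re(A'/A)\le-1/C$. Hence
$|A(Z+t)|\le e^{-t/C}|A(Z)|$. After an integration by parts, the left side of
\eqref{airy2} is at least $|A(Z)|/(1+Ca)$, which proves \eqref{airy2}. The other
statements hold because the zeros of $\Ai$ are negative and, for $|\arg t|\le5\pi/6$,
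\[
\frac{\Ai'(t)}{\Ai(t)}=-t^{1/2}(1+o(1)),\qquad
\frac{\Ai'(t)}{\int_t^\infty\Ai}=-t\big(1+t^{-3/2}+O(|t|^{-3})\big)
\]
by the classical expansions \cite{Ol}.
\end{proof}

\begin{lemma}[{\cite[Theorem V.3.7]{EN}}]\label{qc}
Let $S(t)=e^{t\cL}$ be a $C_0$-semigroup such that some $S(t_0)$ is at distance less
than one from the compact operators. Then the spectrum of $\cL$ in $\Re\lambda\ge0$
consists of finitely many eigenvalues. If there are none, $\|S(t)\|$ decays
exponentially. If their largest real part is $\Lambda>0$, then
$\|S(t)\|\ls e^{3\Lambda t/2}$.
\end{lemma}

We also use the standard estimates for the Lam\'e and Stokes systems \cite{Ga,MN}. For
$\varphi$ of zero mean, let $\cB\varphi\in H^1_0(\Omega_L)$ be the velocity in the
unforced Stokes problem with divergence $\varphi$. Then
\begin{equation}\label{Bog}
\|\cB\varphi\|_{H^1}\ls\|\varphi\|_{L^2}\ls\|\nabla\varphi\|_{H^{-1}},\qquad
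\|\cB\dv f\|_{L^2}\ls\|f\|_{L^2}\quad\text{if }f_2|_{\pt\Omega_L}=0 .
\end{equation}
The last bound is dual to the $H^2$ estimate for the Stokes system.

\subsection{System of equations for the perturbation}
The perturbation vanishes on the walls, except for $\varphi$, and solves
\begin{equation}\label{pert}
\begin{cases}
\pt_t\varphi+\bu\cdot\nabla\varphi+\varrho\dv\psi+\rho'\psi_2=0,\\
\varrho(\pt_t\psi+\bu\cdot\nabla\psi+\psi_2e_1)+\ep^{-2}\nabla(T\varphi+\varrho\theta)
 =\mu\Delta\psi+\beta\mu\nabla\dv\psi,\\
\frac{\varrho}{\gamma-1}(\pt_t\theta+\bu\cdot\nabla\theta+T'\psi_2)+\varrho\fT\dv\psi
 =\kappa\Delta\theta+\ep^2\Phi,
\end{cases}
\end{equation}
where $\Phi=2\mu(\pt_y\psi_1+\pt_x\psi_2)+2\mu|\mathbb D\psi|^2+\mu'(\dv\psi)^2$. We use
the classical local theory \cite{MN,VZ}: for fixed parameters there are $r_0,t_0>0$
such that each $w_0\in\mathcal Z$ with $\|w_0\|_{H^2}\le r_0$ generates a unique strong
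solution on $[0,t_0]$.

For a mode $e^{\lambda t+ikx}(\varphi,u,v,\theta)(y)$ we write $\Delta=\pt_y^2-k^2$ and
\[
p=\ep^{-2}(T\varphi+\rho\theta),\qquad \sigma=\lambda+iky,\qquad d=iku+v',\qquad
\omega=u'-ikv .
\]
If $k>0$, we put $\lambda=-ikc$, so that $\sigma=ik(y-c)$ and $\Re\lambda=k\Im c$. The
linearized continuity equation is
\begin{equation}\label{d}
d=\rho(\sigma\theta+T'v)-\ep^2\sigma p .
\end{equation}
Since $\ep^2=M^2+m$, the whole linearized system is equivalent to
\begin{subequations}\label{lin}
\begin{align}
M^2\sigma p+d&=Q:=\mu\Pra^{-1}\Delta\theta+2m\mu(u'+ikv),\label{la}\\
\rho(\sigma u+v)+ikp&=F_1:=\mu(\Delta u+i\beta kd),\label{lb}\\
\rho\sigma v+p'&=F_2:=\mu(\Delta v+\beta d'),\label{lc}\\
\rho(\sigma\theta+T'v)-m\sigma p&=Q,\label{ld}
\end{align}
\end{subequations}
with $u=v=\theta=0$ at $y=0,1$. In terms of $\Pi=p-\mu(1+\beta)d$, the momentum
equations read
\begin{equation}\label{Pi}
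\rho(\sigma u+v)+ik\Pi=\mu\omega',\qquad \rho\sigma v+\Pi'=-ik\mu\omega .
\end{equation}
Eliminating $\Pi$ and using \eqref{d}, and rewriting \eqref{ld}, we find
\begin{align}
(\sigma-\mu T\Delta)\omega&=\sigma(\rho T'u+\ep^2p-\rho\theta),\label{vort}\\
(\sigma-\Pra^{-1}\mu T\Delta)\theta&=-T'v+mT\sigma p+2m\mu T(\omega+2ikv).\label{temp}
\end{align}

By \eqref{d}, $(1+\mu(1+\beta)\ep^2\sigma)d=\rho(\sigma\theta+T'v)-\ep^2\sigma\Pi$.
Therefore \eqref{lin} is a first order system for $(u,v,\omega,\Pi,\theta,\theta')$
whose coefficients are holomorphic in $(y,\lambda)$ near every point with $T\ne0$ and
$\Re\sigma\ge0$. The zeros of $T$ are real and lie outside $[0,1]$. So for
$\Re\lambda\ge0$ all solutions extend holomorphically to a neighborhood of the closure of
\[
\Sigma=\{y\in\mathbb C:\ 0<\Re y<1,\ \Im y<0\}.
\]

In the study of \eqref{lin} we use only that $T>0$ on $[0,1]$ and $T''=-m\Pra$. The
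reflection
\begin{equation}\label{sym}
T(y)\mapsto T(1-y),\qquad c\mapsto1-\bar c,\qquad
(u,v,p,\theta)(y)\mapsto\overline{(-u,-v,p,\theta)(1-\bar y)}
\end{equation}
exchanges the walls and preserves \eqref{lin}, $\Re\lambda$, $M_w$ and $M_*$.

\subsection{The inviscid system}
Let $k>0$, $z=y-c$ and $\xi=v/\sigma$. For $\mu=0$, equations \eqref{la}--\eqref{lc}
become
\begin{equation}\label{inv}
\xi'=\Big(\frac T{z^2}-M^2\Big)p,\qquad p'=k^2\rho z^2\xi,\qquad u=-\xi-\frac{Tp}z .
\end{equation}
For $\Im c\ge0$, an \emph{inviscid mode} is a nonzero solution in $\Sigma$ such that
$v\to0$ at $y=0$ and $y=1$. The pressure solves
\begin{equation}\label{SL}
(Tz^{-2}p')'+k^2(M^2-Tz^{-2})p=0,
\end{equation}
which has a regular singular point at $z=0$ with exponents $0$ and $3$. For $c$ near
$[0,1]$, the Frobenius method gives the basis
\begin{equation}\label{Frob}
\begin{aligned}
(\xi_r,p_r)&=\big(1+O(z^2),\ \tfrac13k^2\rho(c)z^3+O(z^4)\big),\\
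(\xi_s,p_s)&=\big(-T(c)z^{-1}+O(z),\ 1+O(z^2)\big)+T'(c)(\xi_r,p_r)\log z,
\end{aligned}
\end{equation}
with $p_s\xi_r-\xi_sp_r=1$. The remainders are holomorphic in $(y,c,k)$ and real for
real arguments, and we take $\arg z\in[-\pi,0]$. Put $D_j=\xi_r|_{y=j}$ for $j=0,1$.

For $c\notin[0,1]$ let $\cE(c)=\xi(1)$, where $(\xi,p)(0)=(0,1)$. From $\Im c>0$ this
function extends holomorphically across $(0,1)$, and
\begin{equation}\label{Evans}
\cE=D_0\,\xi_s(1)-D_1\,\xi_s(0),\qquad
\Im\cE(c)=\pi T'(c)D_0D_1\quad\text{for }0<c<1 .
\end{equation}
For $c\ne0,1$, inviscid modes correspond to zeros of $\cE$. For $c\in\{0,1\}$, a solution
with $v\to0$ at $y=c$ is a multiple of $(\xi_r,p_r)$.

We need three elementary facts for real $c$.

\smallskip\noindent(F1) If $c\in[0,1]$, the set $\{y\in[0,1]:M^2z^2\le T\}$ is an interval
containing $c$, by concavity. On it both coefficients in \eqref{inv} are nonnegative, so
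$\xi_r\ge1$.

\smallskip\noindent(F2) If $\xi'=ap$, $p'=b\xi$ and a dot denotes the derivative in a
parameter, then $(p\dot\xi-\xi\dot p)'=\dot ap^2-\dot b\xi^2$. Hence, for $c\in[0,1]$ and
at $y=j\ne c$,
\begin{equation}\label{Ij}
\begin{aligned}
p_r\pt_c\xi_r-\xi_r\pt_cp_r&=I_j:=2\int_c^j\Big(\frac{Tp_r^2}{z^3}+k^2\rho z\xi_r^2\Big)dy>0,\\
p_r\pt_k\xi_r-\xi_r\pt_kp_r&=-2k\int_c^j\rho z^2\xi_r^2\,dy .
\end{aligned}
\end{equation}

\noindent(F3) For a nonzero real solution, $\arg(p+i\xi)$ has derivative $-k^2\rho z^2$ at
the zeros of $p$. So on an interval on one side of $c$ its increment is $-\pi$ times the
number of zeros of $p$, up to an error of at most $2\pi$. By Sturm's comparison theorem
for \eqref{SL}, this number tends to infinity with $k$ if $M^2z^2>T$ somewhere in the
interval.

\smallskip
The next lemma rests on an energy--momentum identity of the kind used by Ripa \cite{Ri}
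for shallow water.

\begin{lemma}\label{invstab}
If $M_*\le1$, there is no inviscid mode with $\Im c>0$. If $M_w<1$, there is also none
with $c\in[0,1]$.
\end{lemma}
\begin{proof}
Let $M_w<1$ and $c\in[0,1]$. Then $D_0,D_1\ge1$ by (F1). This excludes $c=0,1$, and
\eqref{Evans} leaves only the case $T'(c)=0$, $c=y_*$. In that case \eqref{Frob} contains
no logarithm, and $u,v,p$ are smooth on $[0,1]$.

It remains to treat this case and the case $\Im c>0$, assuming $M_*\le1$. From \eqref{inv},
\[
(\rho u)'-ik\rho v-M^2\rho p=-\rho'\xi,\qquad v'=-ik(u+M^2zp),\qquad
\rho v=-ik(p+\rho zu).
\]
Multiply the first equation by $i\bar v/k$, integrate by parts and use the other two.
This gives
\begin{equation}\label{Ripa}
\int_0^1\big(\rho|u|^2+\rho|v|^2+M^2|p|^2+(y-\bar c)G\big)dy=0,\qquad
G=2M^2\rho\,\Re(u\bar p)+\rho'|\xi|^2 .
\end{equation}
If $\Im c>0$, the imaginary part yields $\int G=0$. So in both cases $\bar c$ may be
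replaced by $y_*$. Now $(y-y_*)\rho'\ge0$, and $M_*\le1$ implies $M^2(y-y_*)^2\le T$ by
concavity. The integrand is therefore at least $\rho|v|^2$. Thus $\xi=0$, and then $p=0$.
\end{proof}

\section{Uniform estimates}
In this section $\Re\lambda\ge0$, $\mu\le1$, and the constants are independent of $\mu$,
$k$ and $\lambda$. When working with sequences we omit the index and pass to subsequences
freely. The main result is the following.

\begin{proposition}\label{nomode}
Suppose that $M_w<1$ and $k_0>0$. If $\mu$ is small enough, there is no mode with
$\Re\lambda\ge0$ and $k\in\{0\}\cup[k_0,\infty)$.
\end{proposition}
\begin{proof}
This follows from the lemmas below. Take a sequence of such modes with $\mu\to0$, and let
$\sigma_*=\min_{[0,1]}|\sigma|$. By Lemma \ref{basic}, $\Re\lambda$ and $\mu k^2$ are
bounded. Lemmas \ref{sound} and \ref{slow} exclude $k=0$, and Lemma \ref{sound} excludes
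$\sigma_*\to\infty$. So $\sigma_*=k\operatorname{dist}(c,[0,1])$ is bounded, and Lemma
\ref{short} excludes $k\to\infty$. Hence $k$ and $c$ converge, and Lemma \ref{compact}
produces an inviscid mode. By Lemma \ref{invstab} the limit of $c$ lies in
$\R\setminus[0,1]$. This contradicts Lemma \ref{sound}.
\end{proof}

Of the lemmas in this section, only Lemma \ref{short} assumes $M_w<1$.

\subsection{Energy estimates}
Here $\|\cdot\|$ is the norm of $L^2(0,1)$, $|\nabla f|^2=|f'|^2+k^2|f|^2$, and
\[
\cD=|\nabla u|^2+|\nabla v|^2+\beta|d|^2+\frac{\rho}{m\Pra}|\nabla\theta|^2 .
\]

\begin{lemma}\label{basic}
Every mode satisfies $(k,\lambda)\ne(0,0)$, $\cD\not\equiv0$ and
$\Re\lambda+\mu k^2\le C$.
\end{lemma}
\begin{proof}
If $k=\lambda=0$, then $(\rho v)'=0$ by \eqref{d}, so $v=0$. It follows that
$u=\theta=p'=0$, and the mass condition gives $p=0$. If $(k,\lambda)\ne(0,0)$ and
$\cD\equiv0$, then $p=0$ by \eqref{la}.

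Let $e=\rho|u|^2+\rho|v|^2+M^2|p|^2+m^{-1}|\rho\theta-mp|^2$. Multiply the four equations
\eqref{lin} by $\rho\bar p$, $\rho\bar u$, $\rho\bar v$ and
$m^{-1}\rho(\rho\bar\theta-m\bar p)$, and add the real parts. Since $\rho'=-\rho^2T'$,
\[
\Re\lambda\,\rho e+\Re(\rho p\bar v)'
=\rho\,\Re\big(F_1\bar u+F_2\bar v+m^{-1}\rho Q\bar\theta
-\rho v\bar u-m^{-1}\rho^2T'v\bar\theta\big).
\]
Integration by parts and Young's inequality give
\begin{equation}\label{energy}
\Re\lambda\int_0^1\rho e\,dy+\frac\mu2\int_0^1\rho\cD\,dy\le C\|(u,v,\theta)\|^2,
\end{equation}
which implies the last assertion.
\end{proof}

Next we show that viscosity damps the sound waves that have no critical layer.

\begin{lemma}\label{sound}
There is no sequence of modes with $\mu\to0$ such that
\begin{itemize}
\item[(i)] $\sigma_*=\min_{[0,1]}|\sigma|$ is bounded away from zero;
\item[(ii)] either $k=0$, or $|\Im\sigma|\ge|\sigma|/2$ on $[0,1]$;
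\item[(iii)] either $k$ is bounded, or $\sigma_*\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\xi=v/\sigma$, $X=(u+\xi)/\sigma$ and $\Theta=\rho(\theta+T'\xi)$. Then \eqref{lin}
becomes
\[
\rho\sigma^2X+ikp=F_1,\quad \rho\sigma^2\xi+p'=F_2,\quad
ikX+\xi'=\frac d\sigma=\frac Q\sigma-M^2p,\quad mp=\Theta-\frac Q\sigma .
\]
Testing the first two equations with $(\bar X,\bar\xi)$ and using the last two, we obtain
\begin{equation}\label{disp}
\int_0^1\Big(\rho\sigma^2(|X|^2+|\xi|^2)+M^2|p|^2+\frac{|Q|^2}{m|\sigma|^2}\Big)dy
=\int_0^1\Big(F_1\bar X+F_2\bar\xi+\frac{\Theta\bar Q}{m\bar\sigma}\Big)dy .
\end{equation}
The functions $X,\xi,\Theta$ vanish at the walls. After integration by parts the right
side equals $-\mu\int\sigma|\sigma|^{-2}\cD\,dy+\mu R$, where by (i)
\[
|R|\ls\int_0^1\frac{\cD^{1/2}}{|\sigma|}
\Big(|\theta|+\frac{k|u|+k|\theta|+|v|+|\nabla v|}{|\sigma|}\Big)dy .
\]
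If $k=0$, multiply \eqref{disp} by $\bar\lambda/|\lambda|$ and take the real part.
Otherwise take the imaginary part, noting that $\Im\sigma$ has a fixed sign and
$\Im(\sigma^2)=2\Re\lambda\,\Im\sigma$. In both cases the terms on the left have the
favorable sign, and
\begin{equation}\label{dR}
\int_0^1\frac{\cD}{|\sigma|}\,dy\le2|R| .
\end{equation}

If $k\to\infty$, then $\sigma_*\to\infty$ and the bracket in the bound for $R$ is
$o(1)\cD^{1/2}$. This forces $\cD\equiv0$, which is impossible. So $k$ is bounded and
$|\sigma|\approx\sigma_*$. Normalizing $\int\cD=1$, we get from \eqref{dR}
\begin{equation}\label{dR2}
1\ls\|\theta\|+\sigma_*^{-1}\big(\|u\|+\|v\|_{H^1}\big).
\end{equation}
If $\sigma_*\to\infty$, then \eqref{d} and \eqref{ld} show that $\rho\theta-\ep^2p$ and
$\rho\theta-mp$ tend to zero in distributions. As $m\ne\ep^2$, Rellich's theorem gives
$\|\theta\|\to0$, contrary to \eqref{dR2}.

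Finally let $k$ and $\lambda$ converge. By \eqref{d}, $p$ is bounded in $L^2$, and by
\eqref{Pi}, $\Pi$ is bounded in $H^1$. So $(u,v,p,\theta)$ converges in $L^2$, and
\eqref{d} shows that $v$ converges in $H^1$. The limit solves \eqref{lin} with $\mu=0$ and
has $u,v,\theta\in H^1_0$. By \eqref{ld}, $p(0)=v(0)=0$. Since $\sigma$ does not vanish,
$(v,p)$ solves a regular first order system. Hence the limit is zero, again contrary to
\eqref{dR2}.
\end{proof}

\begin{lemma}\label{slow}
There is no mode with $k=0$ if $|\lambda|+\mu$ is small enough.
\end{lemma}
\begin{proof}
We have $\lambda\ne0$. Let $\xi$ and $\Theta$ be as above, $U=u+\xi$ and
$\varpi=\ep^2p$. Write $f^\circ=f-\int_0^1f$. By \eqref{d}, $\xi'=\Theta-\varpi$.
Differentiating $\theta=T\Theta-T'\xi$ twice and using $T''=-m\Pra$, we find
\begin{equation}\label{k0}
\lambda\rho U=\mu(U'-\Theta+\varpi)',\qquad
\frac Q{m\mu}=\frac{(T\Theta')'+T'\varpi'}{m\Pra}+2U'-\Theta .
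\end{equation}
Testing the first equation with $\bar U$ gives
$\|U'\|^2-\Re\int U'\bar\Theta\le\|\varpi^\circ\|\|U'\|$. Next test \eqref{lc} with
$\bar v$, and use $v'=Q-M^2\lambda p$, $mp=\Theta-Q/\lambda$ and $\Re\lambda\ge0$:
\[
\mu(1+\beta)\|v'\|^2\le\Re\int p\bar v'\le\Re\int p\bar Q\le\frac1m\Re\int Q\bar\Theta .
\]
Insert \eqref{k0}, divide by $\mu$, and add twice the inequality for $U$. The result is
\begin{equation}\label{k02}
\|v'\|^2+\int\frac{T|\Theta'|^2}{m\Pra}+\|\Theta\|^2+2\|U'\|^2-4\Re\int U'\bar\Theta
\ls\|\varpi^\circ\|\,\|(U',\Theta')\| .
\end{equation}
Now $T\ge\min\{T(0),T(1)\}+\frac{m\Pra}2y(1-y)$, and expansion in Legendre polynomials
gives
\[
\int_0^1y(1-y)|\Theta'|^2dy\ge2\|\Theta^\circ\|^2 .
\]
Since $\int U'=0$, the left side of \eqref{k02} is at least
\[
\|v'\|^2+C^{-1}\|\Theta'\|^2+2\|U'-\Theta^\circ\|^2\gtrsim\|(v',U',\Theta')\|^2 .
\]
But $\|\varpi^\circ\|\ls(|\lambda|+\mu)\|v'\|$ by \eqref{lc}. Hence $v=U=\Theta=0$, so
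$\cD\equiv0$, contrary to Lemma \ref{basic}.
\end{proof}

\subsection{Estimates on a complex contour}
In the rest of this section we fix $K>1$ and assume that $\mu$ is small and
\begin{equation}\label{range}
k\ge1/K,\qquad \Im c\ge0,\qquad |c|\le K,\qquad \mu k^2\le K .
\end{equation}
Constants may depend on $K$, and $o(1)$ refers to $\mu\to0$. Let $\Gamma$ be the curve
\[
y=Y(s)=s-i\tau s(1-s),\qquad 0\le s\le1 .
\]
We fix $\tau>0$ so small that $|\arg T|,|\arg Y'|\le\pi/20$ on $\Gamma$. When $M_w<1$ we
also require
\begin{equation}\label{tau}
\Re\big[Y'\big(1-M^2\rho(Y)(Y-c)^2\big)\big]>0\qquad\text{for all }s,c\in[0,1].
\end{equation}
Except in $Y'$, primes still denote $\pt_y$. Set $h=(\mu k^2)^{1/3}\ls1$ and
\[
\|f\|_\Gamma^2=k\int_0^1|f(Y(s))|^2ds .
\]
The advantage of $\Gamma$ is that on it
\begin{equation}\label{sigma}
\tau ks(1-s)\le\Re\sigma\le|\sigma|\ls k,\qquad
|\sigma(j)|\ls|\sigma|\quad\text{for }|s-j|\le\tfrac12,\ j=0,1 .
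\end{equation}

\begin{lemma}\label{res}
Let $a\in\{1,\Pra^{-1}\}$. If $(\sigma-a\mu T\Delta)f=G$ on $\Gamma$ and $f(0)=f(1)=0$, then
\[
\|\sigma f\|_\Gamma\ls\|G\|_\Gamma,\qquad
\|f\|_\Gamma\ls\Big\|\frac G{|\sigma|+h}\Big\|_\Gamma .
\]
\end{lemma}
\begin{proof}
Let $P_\ell=\sigma+\ell-a\mu T\Delta$ for $\ell\ge0$. For a weight $g(s)$ with
$|\arg g|\le\pi/4$, integration by parts gives
\begin{equation}\label{weight}
\Re\int gP_\ell f\,\bar f\,ds\ge\frac\mu C\int|g||f_s|^2ds
+\int\Big(\Re\big(g(\sigma+\ell)\big)-C\mu|g|-C\mu\frac{|g_s|^2}{|g|}\Big)|f|^2ds .
\end{equation}
Poincar\'e's inequality on the two end intervals of length $h/k=(\mu/k)^{1/3}$ shows that
\[
h\int|f|^2ds\ls\int\big(ks(1-s)|f|^2+\mu|f_s|^2\big)ds .
\]
Since $\mu=o(h)$, the choice $g=1$, $\ell=0$ yields
$h\|f\|_\Gamma\ls\|P_0f\|_\Gamma$.

Next take $\ell=K_1h$ and $g=|\sigma+\ell|^{2j-1}e^{-\frac i2\arg(\sigma+\ell)}$ with
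$j=0,1$. Then $\Re(g(\sigma+\ell))\ge|g||\sigma+\ell|/\sqrt2$, while
$|g_s|\ls k|g|/\ell$ and $\mu k^2/\ell^2=\ell/K_1^3$. For a large fixed $K_1$,
\eqref{weight} gives
\[
\|(\sigma+\ell)^jf\|_\Gamma\ls\|(\sigma+\ell)^{j-1}P_\ell f\|_\Gamma .
\]
In particular the Dirichlet problem for $P_\ell$ is uniquely solvable. The case $j=1$
proves the first estimate, because $P_\ell f=G+\ell f$. For the second, solve
$P_\ell f_1=G$ with zero boundary values. The case $j=0$ bounds $f_1$ as required, and
$P_0(f-f_1)=\ell f_1$ gives $\|f-f_1\|_\Gamma\ls\|f_1\|_\Gamma$.
\end{proof}

The vorticity layer at the lower wall is
\[
E_0(y)=\frac{A'(Z(y))}{A'(Z(0))},\qquad Z(y)=\frac{y-c-i\mu T(0)k}{\hat\delta},\qquad
\hat\delta=\Big(\frac{\mu T(0)}k\Big)^{1/3},
\]
and the layer $E_1$ at the upper wall is defined through \eqref{sym}, which maps $\Gamma$
to itself. Thus $\sigma E_j=\mu T(j)\Delta E_j$ and $E_j(j)=1$. Their widths are
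\begin{equation}\label{widths}
\delta_j=\Big(\frac\mu{|\sigma(j)|+h}\Big)^{1/2},\qquad
\Big(\frac\mu k\Big)^{1/2}\ls\delta_j\le\frac hk=o(1).
\end{equation}

\begin{lemma}\label{layer}
We have $|E_j(Y(s))|\ls e^{-|s-j|/(C\delta_j)}$ and
$|\int_\Gamma E_0e^{-ky}dy|\gtrsim\delta_0$.
\end{lemma}
\begin{proof}
It suffices to consider $E_0$. On $\Gamma$ we have $\Im Z\le0$ and
$1+|Z|\approx(|\sigma|+h)/h$. In particular
$\hat\delta(1+|Z(0)|)^{-1/2}\approx\delta_0$. By \eqref{airy1} and $|\arg Y'|\le\pi/20$,
\[
\hat\delta\,\frac d{ds}\log|E_0(Y(s))|\le-C^{-1}(1+|Z|)^{1/2}+C\mathbf 1_{\{|Z|\le C\}} .
\]
The set where $|Z|\le C$ has length $O(\hat\delta)$. Integrating and using \eqref{sigma}
for $s\le\frac12$, we obtain the pointwise bound. The same differential inequality holds
for real $y\ge1$, so $\int_1^\infty|E_0|dy=o(\delta_0)$. By Cauchy's theorem,
$\int_\Gamma E_0e^{-ky}dy=\int_0^\infty E_0e^{-ky}dy+o(\delta_0)$. Now apply \eqref{airy2}
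with $a=k\hat\delta\ls1$.
\end{proof}

The next lemma is the central estimate. For later use we allow $v(1)\ne0$, and assume only
\begin{equation}\label{five}
u=\theta=0\ \text{ at }y=0,1,\qquad v(0)=0,\qquad
\text{and either }v(1)=0\text{ or }|c-1|\ge1/K .
\end{equation}

\begin{lemma}\label{key}
Let $(u,v,p,\theta)$ solve \eqref{lin} and \eqref{five}, and let
$\cN=\|(u,v,p)\|_\Gamma$. Then $\omega=a_0E_0+a_1E_1+\tilde\omega$ with
$\tilde\omega(0)=\tilde\omega(1)=0$, and
\begin{equation}\label{keyest}
\delta_0|a_0|+\delta_1|a_1|+\|(\tilde\omega,\theta)\|_\Gamma
+k^{-1}\|(d,v',\Pi')\|_\Gamma\ls\cN .
\end{equation}
\end{lemma}
\begin{proof}
Since $E_0(1)$ and $E_1(0)$ are $o(1)$, the boundary conditions on $\tilde\omega$ determine
$a_0$ and $a_1$. Let $\mathcal A=\delta_0|a_0|+\delta_1|a_1|$ and
$\mathcal R=\mu h^{-1}\|\omega\|_\Gamma$. We have $\|E_j\|_\Gamma\ls(k\delta_j)^{1/2}$, so
\eqref{widths} and \eqref{range} give
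\begin{equation}\label{Rsmall}
\mathcal R\ls h^{-1}\big((\mu k)^{3/4}\mathcal A+\mu\|\tilde\omega\|_\Gamma\big)
\ls\mu^{3/8}\big(\mathcal A+\|\tilde\omega\|_\Gamma\big).
\end{equation}

The first estimate of Lemma \ref{res}, applied to \eqref{temp}, gives
$\|\sigma\theta\|_\Gamma\ls k(\cN+\mathcal R)$. By \eqref{d} and \eqref{Pi},
\[
\|(d,v',\Pi')\|_\Gamma\ls k(\cN+\mathcal R).
\]
Hardy's inequality and \eqref{sigma} give $\|v/\sigma\|_\Gamma\ls k^{-1}\|v'\|_\Gamma$.
If $v(1)\ne0$, we use here that $|\sigma|\gtrsim k$ for $s\ge\frac12$. Since
$\mu k\ls h$, the second estimate of Lemma \ref{res} now yields
$\|\theta\|_\Gamma\ls\cN+\mathcal R$. By \eqref{vort},
\[
(\sigma-\mu T\Delta)\tilde\omega=\sigma\Big(\rho T'u+\ep^2p-\rho\theta
+\sum_ja_j\Big(\frac T{T(j)}-1\Big)E_j\Big).
\]
The last sum has norm $\ls\sum|a_j|\delta_j(k\delta_j)^{1/2}\ls h^{1/2}\mathcal A$. Using
Lemma \ref{res} once more, and then \eqref{Rsmall}, we get
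\begin{equation}\label{omr}
\|\tilde\omega\|_\Gamma\ls\cN+(h^{1/2}+\mu^{3/8})\mathcal A .
\end{equation}

It remains to use the non-slip condition. With $g=(1-y)e^{-ky}$,
\[
\Big|\int_\Gamma\omega g\,dy\Big|=\Big|\int_\Gamma(ug'+ikvg)\,dy\Big|\ls\cN .
\]
By Lemma \ref{layer}, $|\int_\Gamma E_0g|\gtrsim\delta_0$ and
$|\int_\Gamma E_1g|\ls\delta_1^2$. Also
$|\int_\Gamma\tilde\omega g|\ls k^{-1}\|\tilde\omega\|_\Gamma$. Together with the
reflected estimate, this gives
$\mathcal A\ls\cN+k^{-1}\|\tilde\omega\|_\Gamma+o(1)\mathcal A$. Since $h^{1/2}/k=o(1)$,
\eqref{omr} implies $\mathcal A+\|\tilde\omega\|_\Gamma\ls\cN$, and \eqref{keyest} follows.
\end{proof}

\subsection{Limits as the Reynolds number tends to infinity}
We now consider sequences of solutions of \eqref{lin}, \eqref{range} and \eqref{five}
with $\mu\to0$ and $\cN=1$. We begin with short waves.

\begin{lemma}\label{short}
If $M_w<1$, there is no such sequence with $v(1)=0$, $k\to\infty$ and
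$\operatorname{dist}(c,[0,1])\to0$.
\end{lemma}
\begin{proof}
We first show that the layers carry little velocity. Since
$(\omega+id)e^{-ky}=((u+iv)e^{-ky})'$, its integral over $\Gamma$ vanishes. By \eqref{d},
\eqref{keyest} and $|\sigma|\ls|\sigma(0)|+ks$, the contribution of $d$ is
$O(k^{-1}(1+|\sigma(0)|))$. Those of $\tilde\omega$ and $a_1E_1$ are $O(k^{-1})$, the
latter because $k\delta_1\ls1$. Lemma \ref{layer} and \eqref{sym} therefore give
$\delta_j|a_j|\ls k^{-1}(1+|\sigma(j)|)$. Moreover
$(k\delta_j)^2=h^3/(|\sigma(j)|+h)\ls(1+|\sigma(j)|)^{-1}$. Hence
\[
\tilde u:=u+a_0\int_y^1E_0-a_1\int_0^yE_1
\]
satisfies
\[
\|\tilde u-u\|_\Gamma\ls\sum_j\delta_j|a_j|(k\delta_j)^{1/2}\ls k^{-1/4},\qquad
\tilde u'=ikv+\tilde\omega .
\]

Use the variable $t=ks$, in which $\|\cdot\|_\Gamma$ is the norm of $L^2(0,k)$. Below,
$o(1)$ refers to this norm. The functions $\tilde u,v,\Pi$ are bounded in $H^1(0,k)$, and
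\begin{equation}\label{tt}
u=\tilde u+o(1),\qquad p=\Pi+o(1),\qquad \pt_t\tilde u=iY'v+o(1).
\end{equation}
We claim that
\begin{equation}\label{neg}
\int_0^k\frac{F_1}k\,\bar\phi\,dt\to0,\qquad\int_0^k\frac Qk\,\bar\phi\,dt\to0
\qquad\text{whenever }\|\phi\|_{H^1(0,k)}\ls1 .
\end{equation}
Indeed, $F_1/k$ and $Q/k$ equal $\mu k$ times operators of second order in $t$, with
uniformly smooth coefficients, applied to $(u,v,\theta)$. As $\mu k\to0$, \eqref{neg}
holds for $\phi$ bounded in $H^2_0(0,k)$. By \eqref{la} and \eqref{lb}, $F_1/k$ and $Q/k$
are also bounded in $L^2$. Cutting off and mollifying, we can approximate a sequence
bounded in $H^1$, to any fixed accuracy in $L^2$, by one bounded in $H^2_0$. This proves
\eqref{neg}.

By \eqref{lb}, $F_1/k=i\phi+o(1)$ with $\phi=\Pi+\rho(y-c)\tilde u$. So \eqref{neg} gives
$p=-\rho(y-c)u+o(1)$. Then \eqref{la} reads
\[
Y'Q/k=iY'\big(1-M^2\rho(y-c)^2\big)u+\pt_tv+o(1).
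\]
Multiply by $\overline{\tilde u}$, integrate the second term by parts, and use \eqref{tt}
and \eqref{neg}. We obtain
\[
\int_0^k\Big(Y'\big(1-M^2\rho(y-c)^2\big)|u|^2+\overline{Y'}|v|^2\Big)dt\to0 .
\]
By \eqref{tau}, $u$ and $v$ are $o(1)$, and hence so is $p$. This contradicts $\cN=1$.
\end{proof}

\begin{lemma}\label{compact}
Suppose that $k$ and $c$ converge. Along a subsequence, $(u,v,p)$ converges in
$L^2(\Gamma)$ to a nonzero solution of \eqref{inv}, and $(v,\Pi)$ converges uniformly on
$\Gamma$ to its components $(v,p)$.
\end{lemma}
\begin{proof}
By \eqref{keyest}, $v$ and $\Pi$ are bounded in $H^1$, $p-\Pi\to0$ in $L^2$, and
$u'=\omega+ikv$ is bounded in $L^1$. This gives the convergence, and the limit has
$\cN=1$. The terms $F_1,F_2,Q$ tend to zero in distributions. Since $\sigma\ne0$ in
$\Sigma$, the limit is the restriction of a holomorphic solution of \eqref{inv}.
\end{proof}

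Finally we compute the first viscous correction for a wave travelling with the lower
wall. Suppose that $D_1=0$ at $(k,c)=(k_*,0)$. At this point put
\[
p_*=p_r(1)\ne0,\qquad I=I_1>0,\qquad J=2k_*\int_0^1\rho y^2\xi_r^2\,dy>0,
\]
and let $\delta=(\mu T(0)/k_*)^{1/3}$.

\begin{lemma}\label{TS}
Suppose that $(k-k_*)/\delta\to\alpha$ and $c/\delta\to\zeta$. Then
\[
\frac{v(1)}{\delta\,\Pi(1)}\to\frac{ik_*}{p_*^2}\big(I\zeta+\rho(0)H(\zeta)-J\alpha\big).
\]
\end{lemma}
\begin{proof}
The limit in Lemma \ref{compact} has $c=0$ and $v(0)=0$, so it is $B(\xi_r,p_r)$ with
$B\ne0$. In particular $\Pi(1)\to Bp_*$. Note that $\delta_0\approx\delta$ and
$\delta_1\approx\mu^{1/2}$.

\emph{Step 1: the pressure at the lower wall.} Let $u_b=a_0\int_0^yE_0$ and
$v_b=-ik\int_0^yu_b$. By \eqref{keyest}, $u=u_b+O(s^{1/2})$ for $s\le\frac12$. The limit
of $u$ is $-B(\xi_r+Tp_r/y)$, which tends to $-B$ as $y\to0$. Letting first $\mu\to0$ and
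then $s\to0$, we find
\begin{equation}\label{match}
a_0\int_\Gamma E_0\,dy\to-B .
\end{equation}
Now let $s\le\delta$. There $\sigma=O(\delta)$ and $v=O(s^{1/2})$, so
$\int_0^\delta|d|ds\ls\delta^{3/2}$ by \eqref{d}. Hence $v=v_b+O(\delta^{3/2})$.
Furthermore
\[
\sigma u_b+v_b=a_0\int_0^y\sigma E_0=\mu T(0)\big(a_0E_0'(y)-a_0E_0'(0)-k^2u_b\big),
\]
and this quantity is $O(\delta)$. The two equations \eqref{Pi} therefore give, for
$s\le\delta$,
\[
ik\Pi=\mu a_0E_0'(0)+\mu(\tilde\omega+a_1E_1)'+O(\delta^{3/2}),\qquad
\Pi=\Pi(0)+O(\delta^{3/2}).
\]
Average against a smooth bump of unit mass and width $\delta$, supported in $0<s<\delta$.
After an integration by parts the middle term contributes
$O(\mu\delta^{-3/2})=O(\delta^{3/2})$. Since $Z(0)\to-\zeta$, we have
$\delta^2E_0'(0)/\int_\Gamma E_0\to-A''(-\zeta)/A(-\zeta)$. With \eqref{match} we conclude
that
\begin{equation}\label{Pi0}
\delta^{-1}\Pi(0)\to-B\rho(0)H(\zeta).
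\end{equation}

\emph{Step 2: the heat flux at the walls.} Write \eqref{ld} as
$\mu\Pra^{-1}\theta''-\rho\sigma\theta=f$. By \eqref{keyest}, $f$ is the sum of a uniformly
bounded function and a function that is $O(\mu^{3/4})$ in $L^2$. In particular
$\mu\|\theta''\|_\Gamma\ls1$, so $\mu|\theta'(0)|\ls1$. The function
\[
G=\exp\big((y-1)(\Pra\,\rho(1)\sigma(1)/\mu)^{1/2}\big)
\]
satisfies $|G|\le e^{-(1-s)/(C\sqrt\mu)}$ on $\Gamma$. Two integrations by parts give
\[
\frac\mu{\Pra}\big[\theta'G\big]_0^1
=\int_\Gamma\big(f+(\rho\sigma-\rho(1)\sigma(1))\theta\big)G\,dy=O(\mu^{1/2}).
\]
Thus $\mu|\theta'(1)|\ls\mu^{1/2}$.

\emph{Step 3: a Wronskian.} Take $(\xi_r,p_r)$ at the current values of $k$ and $c$, and
let $W=\Pi\xi_r-vp_r/\sigma$. From \eqref{la}, \eqref{Pi} and \eqref{inv},
\[
W'=-ik\mu\omega\xi_r+M^2\mu(1+\beta)d\,p_r+ik\mu\omega'\frac{Tp_r}{\sigma^2}
-Q\frac{p_r}\sigma .
\]
By \eqref{Frob}, $p_r/\sigma^2$ is bounded together with its derivatives, and
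$p_r/\sigma=O(\delta^2)$ at $y=0$. Integrate over $\Gamma$, moving the derivatives off
$\omega'$ and $\theta''$. The remaining integrals are $O(\mu)$, because $\omega$, $d$ and
$\theta$ are bounded in $L^1$. The boundary terms are $O(\mu^{1/2})$, by Step 2 and
$|\omega(j)|\ls\mu^{-1/2}$. As $\mu^{1/2}=o(\delta)$,
\[
\Pi(1)D_1-\frac{v(1)p_r(1)}{\sigma(1)}=\Pi(0)D_0+o(\delta).
\]
Here $D_0\to1$, and $\delta^{-1}p_*D_1\to I\zeta-J\alpha$ by \eqref{Ij}. Together with
\eqref{Pi0}, this gives the stated limit, which does not depend on the subsequence.
\end{proof}

\section{Proof of the main theorems}

\subsection{From modes to the nonlinear problem}
In this subsection all parameters, including $\Rey$ and $L$, are fixed, and the constants
may depend on them.

\begin{proposition}\label{principle}
If all $L$-periodic modes have $\Re\lambda<0$, the Couette flow is stable on $\Omega_L$.
If one of them has $\Re\lambda>0$, it is unstable on $\Omega_L$.
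\end{proposition}
\begin{proof}
\emph{Step 1: the linear semigroup.} Let $\cL$ be the linearized operator on $\mathcal X$.
We use the equivalent squared norm $\mathsf E_0=\int\rho e$ from Lemma \ref{basic}. On each
Fourier component, the computation leading to \eqref{energy} shows that the form of
$C-\cL$ is coercive on $L^2\times H^1_0\times H^1_0$, with $C$ independent of $k$. By the
Lax--Milgram and Lumer--Phillips theorems, $\cL$ generates a $C_0$-semigroup $S(t)$, and
along it
\[
\mathsf E_0'+C^{-1}\|(\psi,\theta)\|_{H^1}^2\le C\|(\psi,\theta)\|_{L^2}^2 .
\]
Since $\pt_t\varphi=-\dv(y\varphi e_1+\rho\psi)$, the momentum equation and \eqref{Bog} give
\[
\frac d{dt}\int\rho\psi\cdot\cB\varphi\ge C^{-1}\|\varphi\|_{L^2}^2
-C\|(\psi,\theta)\|_{H^1}^2 .
\]
Subtracting a small multiple of this inequality from the previous one, we find $a>0$ with
\[
\|S(t)w_0\|_{L^2}\le Ce^{-at}\|w_0\|_{L^2}+C\|(\psi,\theta)\|_{L^2((0,t)\times\Omega_L)} .
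\]
By the Aubin--Lions lemma, $w_0\mapsto(\psi,\theta)\in L^2((0,t)\times\Omega_L)$ is
compact. So $S(t)$ has norm at most $2Ce^{-at}$ on a closed subspace of finite
codimension, and Lemma \ref{qc} applies. Each eigenvalue of $\cL$ has an eigenfunction
with a single Fourier component, which is a mode or the conjugate of one.

\emph{Step 2: estimates for the derivatives.} We claim that there are $r_1,a>0$ such
that, as long as $\|w\|_{H^2}\le r_1$, a strong solution of \eqref{pert} satisfies
\begin{equation}\label{damp}
\|w(t)\|_{H^2}^2\ls e^{-2at}\|w_0\|_{H^2}^2+\int_0^te^{-2a(t-s)}\|w(s)\|_{L^2}^2ds .
\end{equation}
We follow the method of \cite{MN}; the computations are justified by mollification. With
$q=\ep^{-2}T\varphi$ and $\mathsf L=\mu\Delta+\beta\mu\nabla\dv$, system \eqref{pert} reads
\begin{equation}\label{qsys}
\ep^2(q_t+\bu\cdot\nabla q)+\dv\psi=g_1,\qquad
\varrho\psi_t-\mathsf L\psi+\nabla q=g_2,\qquad
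\frac{\varrho\theta_t}{\gamma-1}-\kappa\Delta\theta=g_3,
\end{equation}
where
\begin{gather*}
g_1=(T'\varphi-T\rho')\psi_2-T\varphi\dv\psi,\qquad
g_2=-\varrho(\bu\cdot\nabla\psi+\psi_2e_1)-\ep^{-2}\nabla(\varrho\theta),\\
g_3=-\tfrac\varrho{\gamma-1}(\bu\cdot\nabla\theta+T'\psi_2)-\varrho\fT\dv\psi+\ep^2\Phi .
\end{gather*}
Define
\[
\fD=\|q\|_{H^2}+\|(\psi,\theta)\|_{H^3}+\|(\psi_t,\theta_t)\|_{H^1},\qquad
\fN=\|q\|_{H^1}+\|(\psi,\theta)\|_{H^2}+r_1\fD .
\]
The space $H^2$ is an algebra and multiplies $H^1$ and $H^{-1}$. Hence
\[
\|w_t\|_{L^2}+\|g_1\|_{H^2}+\|(g_2,g_3)\|_{H^1}+\|\pt_tg_1\|_{L^2}
+\|\pt_t(g_2,g_3)\|_{H^{-1}}\ls\fN\ls\fD .
\]
In the estimates below, the terms produced by $\psi\cdot\nabla q$ and by $\varrho_t$ are
$O(r_1\fD^2)$. Differentiating \eqref{qsys} in $t$ and testing with
$(q_t,\psi_t,\theta_t)$ gives
\begin{equation}\label{n1}
\frac d{dt}\int\Big(\ep^2q_t^2+\varrho|\psi_t|^2+\frac{\varrho\theta_t^2}{\gamma-1}\Big)
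+C^{-1}\|(\psi_t,\theta_t)\|_{H^1}^2\ls\fN\fD .
\end{equation}
Next write the momentum equation as $-\mathsf L\psi+\nabla q=G$, with
$\|G\|_{H^1}\ls\|\psi_t\|_{H^1}+\fN$. Apply $\pt_x^2$ to it and to the equation for $q$,
and test with $\pt_x^2\psi$ and $\pt_x^2q$. By \eqref{Bog},
$\|\pt_x^2q\|_{L^2}\ls\|\nabla\pt_x^2\psi\|_{L^2}+\|G\|_{H^1}$. Therefore
\begin{equation}\label{n2}
\frac d{dt}\|\pt_x^2q\|_{L^2}^2+C^{-1}\|(\pt_x^2q,\nabla\pt_x^2\psi)\|_{L^2}^2
\ls\|\psi_t\|_{H^1}^2+\fN\fD .
\end{equation}
Eliminating $\pt_y\dv\psi$ from the second component of the momentum equation, we get
\[
\mu(1+\beta)\ep^2\pt_y(q_t+\bu\cdot\nabla q)+\pt_yq
=G_2+\mu(1+\beta)\pt_yg_1+\mu\pt_x(\pt_x\psi_2-\pt_y\psi_1).
\]
Apply $\pt_x$ and test with $\pt_x\pt_yq$; then apply $\pt_y$ and test with $\pt_y^2q$. The
commutators with $y\pt_x$ are $\pt_x^2q$ and $2\pt_x\pt_yq$, respectively. The Lam\'e
estimate gives $\|\pt_x\psi\|_{H^2}\ls\|\nabla\pt_xq\|_{L^2}+\|G\|_{H^1}$. Hence
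\begin{align}
\frac d{dt}\|\pt_x\pt_yq\|_{L^2}^2+C^{-1}\|\pt_x\pt_yq\|_{L^2}^2
&\ls\|(\pt_x^2q,\nabla\pt_x^2\psi)\|_{L^2}^2+\|\psi_t\|_{H^1}^2+\fN\fD,\label{n3}\\
\frac d{dt}\|\pt_y^2q\|_{L^2}^2+C^{-1}\|\pt_y^2q\|_{L^2}^2
&\ls\|\nabla\pt_xq\|_{L^2}^2+\|\psi_t\|_{H^1}^2+\fN\fD .\label{n4}
\end{align}
Elliptic regularity gives $\fD\ls\|\nabla^2q\|_{L^2}+\|(\psi_t,\theta_t)\|_{H^1}+\fN$. Add
\eqref{n1}--\eqref{n4} with successively smaller weights, together with
$\frac d{dt}\|w\|_{L^2}^2\ls\fN\fD$. We obtain a functional $\mathsf E$ with
$\mathsf E'+C^{-1}\fD^2\ls\fN\fD$. For small $r_1$ we have
$\mathsf E\approx\|w\|_{H^2}^2$, by interpolation and the elliptic estimate
$\|(\psi,\theta)\|_{H^2}\ls\|w_t\|_{L^2}+\|w\|_{H^1}+\|w\|_{H^2}^2$. Finally,
$\fN\le2r_1\fD+C(r_1)\|w\|_{L^2}$ by interpolation. This proves \eqref{damp}.

\emph{Step 3: stability.} Dividing by $\varrho$, we write \eqref{pert} as
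$w_t=\cL w+N(w)$, where $N(w)\in\mathcal X$ and $\|N(w)\|_{L^2}\ls\|w\|_{H^2}^2$. Suppose
that all modes have $\Re\lambda<0$. By Step 1, $\|S(t)\|\ls e^{-bt}$ for some
$b\in(0,a)$. Let $R(t)=\sup_{s\le t}e^{bs}\|w(s)\|_{H^2}$. Duhamel's formula and
\eqref{damp} give $R(t)\ls\|w_0\|_{H^2}+R(t)^2$. For small data, continuity and the local
theory yield a global solution with $R\ls\|w_0\|_{H^2}$.

\emph{Step 4: instability.} We use the bootstrap argument of Guo and Strauss \cite{GS}.
Let $\Lambda>0$ be the largest real part of an eigenvalue, and let $w_*$ be a
corresponding smooth eigenfunction of norm one in $L^2$. For $0<\eta'<\eta$ define $t_*$ by
$\eta'e^{\Lambda t_*}=\eta$. For one of the data $w_0=\eta'\Re w_*$ and
$w_0=\eta'\Im w_*$ we have $\|S(t_*)w_0\|_{L^2}\ge\eta/2$. Let
$R(t)=\sup_{s\le t}e^{-\Lambda s}\|w(s)\|_{H^2}$. By Lemma \ref{qc} and \eqref{damp},
\[
\|w(t)-S(t)w_0\|_{L^2}\ls R(t)^2e^{2\Lambda t},\qquad R(t)\ls\eta'+R(t)^2e^{\Lambda t}.
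\]
Fix $\eta$ small. Then, for every $\eta'<\eta$, the solution exists on $[0,t_*]$ with
$R\ls\eta'$, and $\|w(t_*)\|_{L^2}\ge\eta/2-C\eta^2\ge\eta/4$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
An $L$-periodic mode has $k=0$ or $k\ge2\pi/L_0$. The theorem follows from Propositions
\ref{nomode} and \ref{principle}. \qed

\subsection{Proof of Theorem \ref{main2}}
The following observation is used here and in the next subsection. Fix $\mu$ and $k>0$,
and suppose that no mode has $c$ in a given closed disc in $\{\Im c>0\}$. The solutions of
\eqref{lin} form a space of dimension six. So for each $c$ in the disc there is a unique
solution with $v(1)=1$ and the other five boundary values zero, and it depends
holomorphically on $c$. Consequently,
\begin{equation}\label{nozero}
c\mapsto v(1)/\Pi(1)\quad\text{is the reciprocal of a holomorphic function in the disc.}
\end{equation}

By \eqref{sym} we may assume that $M^2>T(1)$. Take $c=0$. By (F3), the angle
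$\arg(p_r+i\xi_r)$ at $y=1$, which is continuous in $k$, tends to $-\infty$ as
$k\to\infty$. Hence the set
\[
\mathcal K=\{k>0:\ D_1=0\text{ at }c=0\}
\]
is unbounded. Fix $k_*\in\mathcal K$ and use the notation of Lemma \ref{TS}. For
$\alpha>0$ let
\[
\Psi_\alpha(\zeta)=I\zeta+\rho(0)H(\zeta)-J\alpha,\qquad
\zeta_\alpha=\frac{J\alpha}{I+\rho(0)},\qquad
r_\alpha=\frac{\rho(0)\zeta_\alpha^{-1/2}}{I+\rho(0)} .
\]
Let $B_\alpha$ be the closed disc with center $\zeta_\alpha+e^{i\pi/4}r_\alpha$ and radius
$r_\alpha/2$. On it $\Im\zeta>r_\alpha/5$, and by \eqref{H},
\[
\Psi_\alpha(\zeta)=(I+\rho(0))\big(\zeta-\zeta_\alpha-e^{i\pi/4}r_\alpha\big)+O(\alpha^{-2})
\qquad\text{as }\alpha\to\infty .
\]
Since $r_\alpha\approx\alpha^{-1/2}$, Rouch\'e's theorem provides $\alpha_0$ such that
$\Psi_\alpha$ has exactly one zero inside $B_\alpha$ for all $\alpha\ge\alpha_0$.

We claim that, for small $\mu$ and $(k-k_*)/\delta\in[\alpha_0,2\alpha_0]$, there is a mode
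with $\Im c\ge\delta r_{2\alpha_0}/5$. Otherwise there is a sequence with $\mu\to0$ and
$(k-k_*)/\delta\to\alpha\in[\alpha_0,2\alpha_0]$ such that no mode has
$c\in\delta B_\alpha$. Lemma \ref{TS} applies along every convergent sequence of points
$\zeta=c/\delta\in B_\alpha$. Therefore the functions \eqref{nozero}, divided by $\delta$,
converge uniformly on $B_\alpha$ to $ik_*p_*^{-2}\Psi_\alpha$. They have no zeros, which
contradicts Hurwitz's theorem.

As $\delta$ is a constant multiple of $\Rey^{-1/3}$, the claim gives the modes in the range
\eqref{window}, and Proposition \ref{principle} gives the instability.

Finally, let $O_n$ be the set of all $2\pi j/k$, where $j\ge1$ is an integer and $k$ satisfies
\eqref{window} strictly for some $k_*\in\mathcal K$ and some $\Rey\ge n$. This set is open.
Its closure contains all the numbers $2\pi j/k_*$, which are dense in $(0,\infty)$ because
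$\mathcal K$ is unbounded. By Baire's theorem, $\bigcap_nO_n$ is the required dense
$G_\delta$ set. \qed

\subsection{Proof of Theorem \ref{main3}}
We first construct inviscid unstable modes.

\begin{lemma}\label{invunst}
If $M_*>1$, then for every sufficiently large $k$ the function $\cE$ has a zero with
$\Im c>0$.
\end{lemma}
\begin{proof}
By \eqref{sym} we may assume that $c_0:=\sqrt{T(0)}/M<y_*$. Fix $c_1\in(c_0,y_*)$. In this
proof the constants are independent of $k$.

\emph{Step 1: the zeros of $D_j$.} By \eqref{Ij}, the zeros of $D_j$ in $[0,1]$ are simple,
and $\arg(p_r+i\xi_r)|_{y=j}$ increases with $c$. This angle equals $\pi/2$ at $c=j$. By (F3),
\begin{equation}\label{count}
\#\{\text{zeros of }D_j\text{ between }j\text{ and }c\}
=\#\{\text{zeros of }p_r(\cdot\,;c)\text{ between }j\text{ and }c\}+O(1).
\end{equation}
In particular the number $N$ of zeros of $D_0$ in $(0,c_1]$ tends to infinity with $k$. By
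(F1) they lie in $(c_0,c_1]$. Let $N_j$ be the number of zeros of $D_j$ in $(0,1)$.

\emph{Step 2: residues.} Consider
\[
f=\frac{\cE}{D_0D_1}=\frac{\xi_s(1)}{D_1}-\frac{\xi_s(0)}{D_0},\qquad
\Im f=\pi T'(c)\quad\text{on }(0,1).
\]
At a zero of $D_j$ we have $\xi_s(j)=-1/p_r(j)$ and $\pt_cD_j=I_j/p_r(j)$. Thus the poles of
$f$ in $(0,1)$ are simple, with real residues. At a zero of $D_0$ the residue is $1/I_0$ if
$D_1\ne0$, and $1/I_0-1/I_1$ if $D_1=0$. We claim that it is positive for $c\le c_1$ and
large $k$.

Let $c\in(c_0,c_1]$ be a common zero. We must show that $I_1>I_0$. On the side of the wall
$j$, use the variable $r=|y-c|$ and set
\[
g_j=r^2/T(y),\qquad b_j=g_j^{-1}-M^2,\qquad \xi=\xi_r,\qquad
P=k^{-1}p_r\operatorname{sgn}z .
\]
Then
\[
\frac{d\xi}{dr}=kb_jP,\qquad\frac{dP}{dr}=kg_j\xi,\qquad
I_j=2k^2\int_0^{|j-c|}\Big(\frac{P^2}{g_j}+g_j\xi^2\Big)\frac{dr}r .
\]
By (F1), $b_j$ changes sign exactly once, at some $r_j<|j-c|$ with $r_j\gtrsim1$. Put
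$S_j=\int_0^{r_j}(1-M^2g_j)^{1/2}dr$. Since
$T(c+r)-T(c-r)=2rT'(c)\ge2rT'(c_1)>0$, we have $r_1>r_0$ and $S_1-S_0\gtrsim1$.

For $r\le1/k$, rescaling gives $\xi\approx1$ and $P\approx kr^3$. On $(0,r_1)$,
\[
\frac d{dr}(\xi P)=k(b_1P^2+g_1\xi^2)\ge2k(1-M^2g_1)^{1/2}\xi P .
\]
Hence $I_1\ge2k(\xi P)(r_1)\gtrsim k^{-1}e^{2kS_1}$. On the other side, fix $\eta>0$ and let
$V=g_0\xi^2+(|b_0|+\eta)P^2$. Then
\[
\frac1V\frac{dV}{dr}\le\frac{C_\eta}r+k(b_0+|b_0|+\eta)\Big(\frac{g_0}{|b_0|+\eta}\Big)^{1/2}
\le\frac{C_\eta}r+2k(1-M^2g_0)_+^{1/2}+Ck\sqrt\eta .
\]
Integrating from $r=1/k$, we get $I_0\le C_\eta k^{C_\eta}e^{2kS_0+Ck\sqrt\eta}$. Taking
$\eta$ small and then $k$ large proves the claim.

\emph{Step 3: the argument along the real segment.} Follow $(0,1)$ from left to right,
passing above the zeros of $D_0D_1$ and above $y_*$. The argument of $D_0D_1$ changes by
$-\pi(N_0+N_1)$. Between its poles, $f$ stays in the upper half-plane for $c<y_*$ and in the
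lower one for $c>y_*$. Passing above a pole adds $\pi$ to $\arg f$. Relative to the branch
of the argument in the half-plane, this is a gain of $0$ or $2\pi$. It is $2\pi$ when
$c<y_*$ and the residue is positive, since $\arg f$ then runs from $\pi$ to $2\pi$. At $y_*$
the function $f$ has at most a simple zero, because $T''\ne0$. So the increment of
$\arg\cE$ is at least
\begin{equation}\label{seg}
2\pi N-\pi(N_0+N_1)-C .
\end{equation}

Let $c\to0$ in $\Im c\ge0$. By \eqref{Frob}--\eqref{Ij}, either $D_1(0)\ne0$ and
$\cE\sim-T(0)D_1(0)/c$, or $D_1(0)=0$ and $\cE\to-(1+T(0)I_1)/p_r(1)\ne0$. The point $c=1$
is similar. We can therefore pass above $0$ and $1$ on semicircles of a small radius
$\eta=\eta(k)$ at the cost of $O(1)$. Thus \eqref{seg} holds for the resulting path from
$-\eta$ to $1+\eta$.

\emph{Step 4: the argument along the arc.} Close the path by the upper half of the circle
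$|c-\frac12|=\frac12+\eta$. For $c$ on it, the solution with $(\xi,p)(0)=(0,1)$ satisfies
\begin{equation}\label{Howard}
(p\bar\xi)(y)=\int_0^y\big(z^2\mathcal Q-M^2|p|^2\big),\qquad
\mathcal Q=k^2\rho|\xi|^2+T|z|^{-4}|p|^2 .
\end{equation}
Let $\Im c>0$. If $\xi$ vanished at a point of $(0,1]$, then \eqref{Howard} would give, on
the corresponding interval,
$|c|^2\int\mathcal Q\le\int y^2\mathcal Q\le\int y\mathcal Q=\Re c\int\mathcal Q$. This means
$|c-\frac12|\le\frac12$, which is the semicircle theorem \cite{Ec}. Hence $\arg\xi(y;c)$ has a
continuous branch for $y\in(0,1]$ and $c$ on the open arc. As $y\to0$ it tends to
$\arg(T(0)c^{-2}-M^2)$, which we may take to be $O(1)$.

Near the end $c=1+\eta$ we have $\Re c>1$, so $\Im(p/\xi)>0$ by \eqref{Howard}. The
increments in $y$ of $\arg\xi$ and of $\arg(p+i\xi)$ then differ by at most $\pi$. The
latter is continuous up to $c=1+\eta$. If $n(c)$ denotes the number of zeros of $p$ in
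$(0,1)$, (F3) gives $\arg\cE(1+\eta)=-\pi n(1+\eta)+O(1)$. Near the other end
$\Im(p/\xi)<0$, and using $p-i\xi$ we get $\arg\cE(-\eta)=\pi n(-\eta)+O(1)$.

The coefficient $Tz^{-2}$ in \eqref{SL} decreases with $|z|$. We compare $p(\cdot\,;1+\eta)$
with $p_r(\cdot\,;1-\eta)$ on $(0,1-\eta)$ by the Sturm--Picone theorem. With
\eqref{count} this gives $n(1+\eta)\ge N_0-C$. Likewise $n(-\eta)\ge N_1-C$. So the
increment of $\arg\cE$ along the arc is at least $\pi(N_0+N_1)-C$.

Adding \eqref{seg}, we see that the contour encloses at least $N-C$ zeros of $\cE$. This is
positive for large $k$.
\end{proof}

We can now prove part (1). Choose $k\in(2\pi/L)\mathbb N$ so large that Lemma
\ref{invunst} applies. Take a small closed disc in $\{\Im c>0\}$ centered at a zero of
$\cE$. We may assume that the inviscid solution with $(\xi,p)(0)=(0,1)$ has $p(1;c)\ne0$ on
the disc. Suppose that, along a sequence $\mu\to0$, no mode has $c$ in the disc. By Lemma
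\ref{compact}, the functions \eqref{nozero} converge uniformly to
$ik(1-c)\cE(c)/p(1;c)$. This limit has an isolated zero, which contradicts Hurwitz's
theorem. So for all small $\mu$ there is a mode with $c$ in the disc, and
$\Re\lambda=k\Im c\ge b>0$. Proposition \ref{principle} gives the instability.

For part (2), suppose that there are modes with $\mu\to0$, $k$ converging to a positive
limit, and $\Re\lambda\ge b>0$. By Lemmas \ref{basic} and \ref{sound}, $\lambda$ is bounded.
Lemma \ref{compact} then yields an inviscid mode with $\Im c>0$, contrary to Lemma
\ref{invstab}. \qed

\end{document}
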